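\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mant}{Mant}
\DeclareMathOperator{\Groth}{Groth}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gys}{gys}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\SL}{\mathrm{SL}}
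\newcommand{\rH}{\mathrm{H}}
\newcommand{\ssi}{\mathrm{ss}}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\hG}{\hat G}
\newcommand{\LG}{{}^LG}

\title{The Kottwitz conjecture with Weil group action\\ for discrete parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hansen, Kaletha and Weinstein computed the contribution of a discrete series representation to the cohomology of a basic local shtuka space, up to a non-elliptic error. They assume the refined local Langlands correspondence and forget the Weil group action. We prove a formula of the shape predicted by Kottwitz which includes the Weil group action and does not assume the correspondence. It holds for every reductive $p$-adic group, every cocharacter, and every discrete series whose Fargues--Scholze parameter is the semisimplification of a discrete parameter $\phi$. The packet in the formula is constructed in the proof, and is indexed by the projective representations of a subgroup of $S_\phi$.
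\end{abstract}

\tableofcontents

\section{Introduction}

Fix a $p$-adic field $F$ with Galois group $\Gamma$ and Weil group $W$, a prime $\ell\ne p$, and a connected reductive group $G/F$. Put $k=\overline{\mathbf Q}_\ell$. A conjugacy class of cocharacters $\mu$, with reflex field $E$, and the basic element $b\in B(G,\mu)$ give a tower of local shtuka spaces $\Sht_{G,b,\mu,K}$ carrying a Satake sheaf $\cS_\mu$. For a finite length representation $\rho$ of $G_b(F)$, the class of
\[
R\Gamma(G,b,\mu)[\rho]=\varinjlim_K R\Hom_{G_b(F)}\bigl(R\Gamma_c(\Sht_{G,b,\mu,K},\cS_\mu),\rho\bigr)
\]
in $\Groth(G(F)\times W_E)$ is denoted $\Mant_{b,\mu}(\rho)$.

Let $\phi\colon W\times\SL_2\to\LG$ be a discrete parameter, with centralizer $S_\phi\subset\hG$ and semisimplification $\phi^\ssi(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. The refined local Langlands correspondence \cite[Conjecture G]{Kal1} predicts packets $\Pi_\phi(G)$ and $\Pi_\phi(G_b)$, and a representation $\delta_{\pi,\rho}$ of $S_\phi$ for each pair of members.

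\begin{cnj}[Kottwitz; see {\cite[Conjecture 1.0.1]{HKW}}]\label{cnj}
If $\phi$ is trivial on $\SL_2$ and $\rho\in\Pi_\phi(G_b)$, then
\[
\Mant_{b,\mu}(\rho)=\sum_{\pi\in\Pi_\phi(G)}\pi\boxtimes\Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu\circ\phi|_{W_E}).
\]
\end{cnj}

Assuming Conjecture G, Hansen, Kaletha and Weinstein prove the image of this identity in $\Groth(G(F))$ for all discrete $\phi$, up to a virtual representation whose character vanishes on elliptic elements \cite[Theorem 1.0.2]{HKW}. They remove the error when the packet and the Fargues--Scholze parameter $\varphi_\rho$ are supercuspidal. Their trace formula gives no information on $W_E$.

Our main theorem restores $W_E$ and dispenses with Conjecture G. A \emph{discrete series} will mean an irreducible essentially square-integrable representation. An element of $\Groth(G(F)\times W_E)$ is \emph{non-elliptic} if the coefficient of each irreducible representation of $W_E$ has character zero on the elliptic regular set. Put $Z=Z(\hG)^\Gamma$, so that basic classes $b'$ correspond to characters $\kappa(b')$ of $Z$. Given a subgroup $Z\subset H\subset S_\phi$ and a $2$-cocycle $\alpha$ of the finite group $H/Z$, let $\Irr_\alpha(H,\kappa)$ be the set of irreducible $\alpha$-projective representations of $H$ on which $Z$ acts by $\kappa$.

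\begin{thm}\label{main}
Let $b\in B(G)$ be basic and let $\rho$ be a discrete series of $G_b(F)$. Suppose that $\varphi_\rho=\phi^\ssi$ for some discrete parameter $\phi$. Then there exist a pair $(H,\alpha)$ as above and, for every basic $b'\in B(G)$, a set $\Pi(G_{b'})$ of discrete series of $G_{b'}(F)$ with a bijection
\[
\Pi(G_{b'})\xrightarrow{\ \sim\ }\Irr_\alpha(H,\kappa(b')),\qquad \pi\mapsto\tau_\pi,
\]
such that $\rho\in\Pi(G_b)$ and the following hold.
\begin{enumerate}
\item For every $\mu$ with $b\in B(G,\mu)$, we have in $\Groth(G(F)\times W_E)$
\begin{equation}\label{eq:main}
\Mant_{b,\mu}(\rho)=\sum_{\pi\in\Pi(G)}\pi\boxtimes\Hom_H\bigl(\tau_\pi^\vee\otimes\tau_\rho,\ r_\mu\circ\phi^\ssi|_{W_E}\bigr)+\mathrm{err},
\end{equation}
with $\mathrm{err}$ non-elliptic. The same holds with any $\rho'\in\Pi(G_{b'})$ in place of $\rho$.
\item If formal degrees are normalized so that Steinberg representations have degree $1$, then $\deg(\pi)/\dim\tau_\pi$ is independent of $b'$ and of $\pi\in\Pi(G_{b'})$.
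\item If $\phi$ is trivial on $\SL_2$, then $\mathrm{err}=0$.
\end{enumerate}
\end{thm}

There is no condition on $G$, $p$, $\mu$ or the depth. The hypothesis on $\varphi_\rho$ weakens the supercuspidality hypothesis of \cite{HKW}, and is expected always to hold. It is known for inner forms of $\mathrm{GL}_n$ \cite{HKW}, for unitary and odd special orthogonal groups \cite{DHKZ}, and for non-singular supercuspidals of tame groups when $p$ does not divide the order of the Weyl group \cite{CF}. By \cite{KL} and compatibility with parabolic induction, it also holds for all Iwahori-spherical discrete series of split adjoint groups, including the exceptional ones.

When the refined correspondence is available, the group and the packet are the expected ones.

\begin{thm}\label{second}
Suppose that $G$ is a $B$-inner form of a quasi-split group, and assume Conjecture G. Let $\phi$ be discrete, and suppose that $\varphi_\rho=\phi^\ssi$ for one basic $b$ and one $\rho\in\Pi_\phi(G_b)$. Then Theorem \ref{main} holds with $H=S_\phi$ and $\Pi(G_{b'})=\Pi_\phi(G_{b'})$ for all $b'$, and $\alpha$ is a coboundary on $S_\phi$.

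If in addition any two elements of $S_\phi$ which are conjugate in $\hG$ are conjugate in $S_\phi$, then $\tau_\pi^\vee\otimes\tau_\rho\cong\delta_{\pi,\rho}$. In that case \eqref{eq:main} is Conjecture \ref{cnj}, extended to all discrete $\phi$.
\end{thm}

We fall short of the full conjecture in three respects. We do not prove the hypothesis on $\varphi_\rho$ in general. We do not prove $H=S_\phi$ without Conjecture G. And without the condition on conjugacy classes, we do not prove that the labelling $\pi\mapsto\tau_\pi$ is the endoscopic one.

\subsection{Outline of the argument, and earlier work}

Results which include the Weil group action have mostly been obtained one family of groups at a time, using Shimura varieties. See \cite{HT,Dat} for $\mathrm{GL}_n$, \cite{BMN} for unitary groups, \cite{Ham1} for $\mathrm{GSp}_4$, and \cite{Pen} for orthogonal and unitary groups. For general $G$ and a \emph{supercuspidal} parameter, the spectral action makes the relevant sheaves on $\Bun_G$ into a module over $\Rep(S_\phi)$ \cite[\S X.2]{FS}, and a formula like \eqref{eq:main} follows up to signs. Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} combined this action with the character formula of \cite{HKW} to study stability and endoscopy.

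When $\phi$ is nontrivial on $\SL_2$, two things go wrong. Hecke operators no longer preserve discrete series. Also, the group visible to the spectral action is the centralizer of $\phi^\ssi$, which is infinite modulo $Z$.

We deal with the first problem in \S\ref{sec:disc}. We extend $\rho$ to a sheaf $\cF_\rho$ on $\Bun_G$ by imposing Casselman's inequalities along all parabolics, in the spirit of weighted cohomology \cite{GHM}. These sheaves span a semisimple category which Hecke operators preserve, and replacing $i_{b*}\rho$ by $\cF_\rho$ removes exactly the term $\mathrm{err}$. We rely here on the finiteness theorems of Hamann--Hansen--Scholze \cite{HHS}.

For the second problem we use the degree two operator $\xi$ familiar from the derived Satake equivalence \cite{BF,AG}. In \S\ref{sec:comm} we show that $\xi$ commutes with a Hecke operator at a second point only up to the class of the diagonal. This is a local relative of the action of Hochschild cochains proposed by Beraldo \cite{Ber}, and of the commutator relations of Liu--Wang \cite{LW} over a global curve. In \S\ref{sec:group} we show that in a semisimple category this relation forces the Hecke action to factor through a subgroup of $S_\phi$. The pair $(H,\alpha)$ then arises as in Ostrik's classification of module categories \cite{Ost}. The character formula of \cite{HKW} enters in \S\ref{sec:app}, where it determines the signs.

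\section{Review of sheaves on $\Bun_G$}

Until \S\ref{sub:proof} the group $G$ is quasi-split, with maximally split maximal torus $T$.

\subsection{Parameters}

Fix an isomorphism $k\cong\mathbf C$. We use a finite Galois form of $\LG$, and put $\g=\operatorname{Lie}(\hG_{\mathrm{der}})$. For a semisimple parameter $\varphi$, write the hyperbolic part of $\varphi(w)$ as $\lambda(|w|)$. Up to conjugacy, $\lambda=\lambda(\varphi)$ lies in $X_*(\hat T)_{\mathbf R}=X^*(T)_{\mathbf R}$, and its dominant representative is $\Gamma$-invariant. Let $h\in\g$ be the projection of $2\lambda$, and put
\[
\g_j=\{u\in\g:\ \operatorname{Ad}\varphi(w)u=|w|^ju\text{ for all }w\in W\}.
\]
Then $h\in\g_0$, the centralizer of $\varphi$ fixes $h$, and $\ad h=2j$ on $\g_j$.

A parameter $\phi$ is \emph{essentially tempered} if $\phi(W)$ is bounded modulo $Z(\hG)$. Discrete parameters are essentially tempered.

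\begin{lem}\label{lem:unique}
An essentially tempered $\phi$ is determined up to conjugacy by $\varphi=\phi^\ssi$.
\end{lem}

\begin{proof}
The $\mathfrak{sl}_2$-triple of $\phi$ has the form $(N,h,N^-)$ with $N\in\g_1$. Since $[\g_0,N]=\g_1$, the element $N$ lies in the unique open orbit of the centralizer of $\varphi$ on $\g_1$. The pair $(N,h)$ determines $N^-$.
\end{proof}

Let $M$ be a Levi subgroup with split centre $A_M$, and let $\sigma$ be an irreducible representation of an inner form of $M$. The \emph{exponent} $e(\sigma)\in X^*(A_M)_{\mathbf R}$ is the absolute value of its central character. It is the restriction of $\lambda(\varphi_\sigma)$ to $A_M$. Here and below we use the compatibility of $\sigma\mapsto\varphi_\sigma$ with central characters, twisting, parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}.

\subsection{Hecke operators and the spectral action}

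We use the six-functor formalism with $k$-coefficients of \cite{HHS,Sch}, which on $\Bun_G$ is the category $D_{\mathrm{lis}}$ of \cite{FS}. We write $\Hom^*(A,B)=\bigoplus_n\Hom(A,B[n])$, and $\chi(A,B)$ for its Euler characteristic.

Let $\Lambda\subset A_G(F)$ be the lattice obtained by evaluating cocharacters at a uniformizer, and fix a character $\omega$ of $\Lambda$. As $\Lambda$ acts on every $G$-bundle, $D(\Bun_G)$ is $k[\Lambda]$-linear. Put
\[
\cD=D(\Bun_G)\otimes_{k[\Lambda],\omega}k.
\]
Central automorphisms respect modifications and parabolic reductions, and act trivially on affine Grassmannians. So all functors and natural transformations below pass to $\cD$, compatibly with the forgetful functor. The group $\Lambda$ will act by $\omega$ on all representations, including those of Levi subgroups of $G$.

\emph{Strata.} Let $j$ be the inclusion of the semistable locus. For $b\in B(G)$ there are adjunctions $i_{b\sharp}\dashv i_b^*\dashv i_{b*}$ and $i_{b!}\dashv i_b^!$ between $\cD$ and the derived category of representations of $G_b(F)$. We always renormalize them as in \cite[\S1.1]{Han}. This changes nothing for basic $b$, and makes them compatible with parameters. An object is \emph{finite} if its stalks are bounded of finite length and almost all zero; equivalently, it is compact and universally locally acyclic (ULA). Between finite objects $\Hom^*$ is finite-dimensional.

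\emph{Hecke operators.} Let $X=\mathrm{Div}^1$. A representation $V$ of $(\LG)^I$ gives a functor $T_V$ from $\cD$ to sheaves on $\Bun_G\times X^I$, with values in the full subcategory of $W^I$-equivariant objects of $\cD$. We write $V*A$ for $T_VA$ with the Weil group action forgotten. This is defined for all $V\in\Rep(\hG)$, preserves finite objects, and has $V^\vee*-$ as adjoint on both sides. We index Hecke operators so that $V*-$ lowers $\kappa$ by the central character of $V$. Then \cite[Proposition 6.4.5]{HKW}, where the dual indexing is used, reads
\begin{equation}\label{eq:sht}
R\Gamma(G,b,\mu)[\rho]\cong i_1^*T_{r_\mu}i_{b*}\rho .
\end{equation}

\emph{Spectral action.} Fix a semisimple parameter $\varphi$. Let $\Spec\cO$ be the connected component of $Z^1(W,\hG)$ containing it, and let $\m\subset\cO^{\hG}$ be its maximal ideal. By \cite[Theorem X.0.1]{FS}, quasi-coherent complexes on $\Spec\cO/\hG$ act on a direct factor of $\cD$. The bundle $V\otimes\cO$, with its tautological $W^I$-action, acts as $T_V$.

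Let $\cD_\varphi$ be the subcategory of this factor on which $\m$ acts locally nilpotently. A finite object $Y$ is the direct sum of its components $Y_\varphi\in\cD_\varphi$. A Bernstein component has only finitely many points with a given parameter. Hence for $A\in\cD_\varphi$ the cohomology of $i_b^*A$ and of $i_b^!A$ is a union of finite length representations.

\begin{lem}\label{lem:euler}
Let $A\in\cD_\varphi$ be killed by a power of $\m$, and suppose $\Hom^*(Y,A)$ is finite-dimensional for all finite $Y$. Then $\chi(Y,A)=0$ for all finite $Y$ with $j^*Y=0$.
\end{lem}

\begin{proof}
We may take $Y=i_{c!}\sigma\in\cD_\varphi$, with $c$ non-basic and $\sigma$ irreducible. Choose a homomorphism $G_c(F)/\Lambda\to\mathbf Z$ which is nonzero on the centre, and let $\tilde\sigma=\sigma\otimes k[u^{\pm1}]$ be the resulting family of twists. Its parameter is not constant, so some element of $\m$ acts on $i_{c!}\tilde\sigma$ by a nonzero Laurent polynomial. Hence a nonzero polynomial kills the cohomology of $C=R\Hom(i_{c!}\tilde\sigma,A)$.

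The fibre of $u-1$ on $C$ is $R\Hom(Y,A)$, which is finite-dimensional. So the $(u-1)$-primary part of $\rH^*(C)$ is finite-dimensional, and the fibre has Euler characteristic zero.
\end{proof}

\subsection{Eisenstein series}

For a parabolic $P$ with Levi quotient $M$, consider $\Bun_M\xleftarrow{\mathfrak q}\Bun_P\xrightarrow{\mathfrak p}\Bun_G$ and the normalized functor $\Eis_P=\mathfrak p_!(\mathfrak q^*(-)\otimes\mathrm{IC}_{\Bun_P})$. It is transitive in $P$, and it preserves finite objects \cite[Theorem 1.2.1]{HHS}. We need two computations from \cite[\S2.2]{HHS}. Let $c\in B(M)$ be basic with image $b\in B(G)$.

\begin{itemize}
\item[(E1)] If $b$ is basic, then $\Eis_P(i_{c!}\sigma)=i_{b!}\operatorname{Ind}_{P_c}^{G_b}\sigma$, with normalized induction.
\item[(E2)] Suppose $M$ is the centralizer of the Newton point $\nu_c$. Then the two opposite parabolics defined by $\pm\nu_c$ can be labelled $P^\pm$ so that $\Eis_{P^+}(i_{c!}\sigma)=i_{b\sharp}\sigma$ and $\Eis_{P^-}(i_{c!}\sigma)=i_{b!}\sigma$.
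\end{itemize}

The next statement is formulated in \cite[\S1.5]{Han}. The argument is that of \cite{BG}, which was adapted to Borel subgroups in our setting in \cite{Ham2}.

\begin{pro}\label{pro:filt}
Let $V\in\Rep(\LG)$, and decompose $V|_{{}^LM}=\bigoplus V_\nu$ according to the characters $\nu$ of $Z(\hat M)^\Gamma$. Then $T_V\Eis_P(B)$ has a finite filtration on $\Bun_G\times X$ with graded pieces $\Eis_P(T_{V_\nu}B)$.
\end{pro}

\begin{proof}
By base change, $T_V\Eis_P(B)$ is a $!$-pushforward from the stack classifying a $P$-bundle, a point of $X$, and a bounded modification of the induced $G$-bundle. Stratify this stack by the semi-infinite orbits $\Gr_P^\nu\subset\Gr_G$ \cite[\S VI.3]{FS}. Excision gives a finite filtration. The $\nu$-th stratum classifies modifications $\mathcal E_P\dashrightarrow\mathcal E'_P$ of $P$-bundles of degree $\nu$.

Factor the map from this stratum to $\Bun_G\times X$ through the stack which remembers only $\mathcal E'_P$ and the modification $\mathcal E_M\dashrightarrow\mathcal E'_M$. The first map is a twisted form of $\Gr_P^\nu\to\Gr_M^\nu$, and the pullback of $\mathfrak q^*B\otimes\mathrm{IC}_{\Bun_P}$ comes from its target. By the constant term property of geometric Satake, the $!$-pushforward of $\cS_V$ along it is $\cS_{V_\nu}$, up to a shift and a half Tate twist proportional to $\langle2\rho_G-2\rho_M,\nu\rangle$. These cancel against the ratio of the pullbacks of $\mathrm{IC}_{\Bun_P}$ along $\mathcal E_P$ and along $\mathcal E_P'$. (This is the computation of \cite[\S IX.7]{FS}, where the cancellation yields compatibility with normalized induction.) The remaining pushforward is $\Eis_P(T_{V_\nu}B)$.
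\end{proof}

\section{Discrete series as sheaves on $\Bun_G$}\label{sec:disc}

\subsection{The main result}

\begin{dfn}
The parameter $\varphi$ is \emph{isolated} if it is not the image of $\varphi_\sigma$ for any proper Levi $M$, basic $c\in B(M)$, and discrete series $\sigma$ of $M_c(F)$ whose exponent is trivial on $A_M\cap G_{\mathrm{der}}$.
\end{dfn}

We will see in Corollary \ref{cor:iso} that $\phi^\ssi$ is isolated whenever $\phi$ is discrete.

Let $\cN$ be the class of objects $\Eis_P(B)_\varphi$, where $B$ is finite with a single parameter $\varphi_M$ lifting $\varphi$, and
\[
\langle\lambda(\varphi_M),\varpi\rangle>0\quad\text{for some $P$-dominant cocharacter $\varpi$ of $A_M\cap G_{\mathrm{der}}$.}
\]
Let $\cT\subset\cD_\varphi$ be the full subcategory of those $A$ with $\Hom^*(Y,A)=0$ for all $Y\in\cN$.

The objects of $\cN$ are compact, so $\cT$ is closed under colimits. Hecke operators for $M$ preserve $\varphi_M$, so by Proposition \ref{pro:filt} and adjunction $\cT$ is stable under $V*-$. It is therefore stable under the whole spectral action.

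\begin{thm}\label{thm:disc}
Suppose $\varphi$ is isolated. For each basic $b$ and each discrete series $\pi$ of $G_b(F)$ with parameter $\varphi$, there is a unique $\cF_\pi\in\cT$ with $j^*\cF_\pi=\pi$. Every object of $\cT$ is a direct sum of shifts of the $\cF_\pi$. Moreover $\Hom^*(\cF_\pi,\cF_{\pi'})$ is $k$ if $\pi=\pi'$, and zero otherwise.
\end{thm}

The compact objects of $\cT$ are then the finite sums. The functor $V*-$ and the left adjoint of $\cT\subset\cD_\varphi$ both preserve compact objects, because their right adjoints preserve sums. So $V*\cF_\pi$ is a finite sum, and Lemma \ref{lem:euler} applies to $A=\cF_\pi$.

\subsection{Exponents of stalks}

\begin{lem}\label{lem:ff}
If $\varphi$ is isolated, then $j^*$ is fully faithful on $\cT$, and for $A\in\cT$ every constituent of the cohomology of $j^*A$ is a discrete series.
\end{lem}

\begin{proof}
Let $b\in B(G)$, and choose $M,c,P^\pm$ as in (E2), allowing $M=G$. Let $\nu$ be the projection to $G_{\mathrm{der}}$ of whichever of $\pm\nu_c$ is $P^+$-dominant. Exponents will be restricted to $G_{\mathrm{der}}$.

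A parabolic of $G_b=M_c$ has the form $Q_c$, where $Q\subset M$ is a parabolic with Levi $L$ and $c$ is represented by a basic element of $B(L)$. Let $Q^+\subset P^+$ be the preimage of $Q$. By (E1), (E2) and second adjointness,
\[
\Hom^*(\Eis_{Q^+}(i_{c!}\sigma'),A)=\Hom^*(\sigma',r_{\overline Q_c}\,i_b^*A)
\]
for every irreducible representation $\sigma'$ of $L_c(F)$, where $r$ is the normalized Jacquet functor. The complex $r_{\overline Q_c}i_b^*A$ decomposes according to exponents, and each nonzero summand receives a nonzero map from a shift of an irreducible representation. So the definition of $\cT$ shows that each of its exponents $e$ satisfies $\langle e,\varpi\rangle\le0$ for all $Q^+$-dominant $\varpi$. That is, $-e$ is a nonnegative combination of the simple roots of $Q^+$.

Now $\nu$ vanishes on the simple roots in $M$ and is positive on the others. So every constituent $\sigma$ of $i_b^*A$ satisfies $\langle e(\sigma),\nu\rangle\le0$. If equality holds, then for every $Q$ the exponents of $r_{\overline Q_c}\sigma$ are nonnegative combinations of roots of $\overline Q$. By Casselman's criterion $\sigma$ is then essentially tempered, with $e(\sigma)=0$. It therefore occurs in the induction of a discrete series of exponent $0$. As $\varphi$ is isolated, this forces $b$ to be basic and $\sigma$ to be a discrete series. For basic $b$ equality is automatic, which proves the second assertion.

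For non-basic $b$ we have found $\langle e(\sigma),\nu\rangle<0$ on $i_b^*A$. The same argument with $P^-$ gives $\langle e(\sigma),\nu\rangle>0$ on $i_b^!A'$, for any $A'\in\cT$. Hence $\Hom^*(i_b^*A,i_b^!A')=0$. By excision, $R\Hom(A,A')$ over a quasicompact open substack is computed on its semistable locus. Passing to the limit proves the first assertion.
\end{proof}

\subsection{Existence of the extension}

\begin{lem}\label{lem:push}
There are autoequivalences $L_n$ of $\cD_\varphi$, $n\geq1$, which preserve finite objects and such that for each $Y\in\cN$ we have $j^*L_nY=0$ for all large $n$.
\end{lem}

\begin{proof}
Fix a rational inner product on $X_*(T)_{\mathbf R}$ invariant under $\Gamma$ and the absolute Weyl group. Use it to regard the dominant $\lambda=\lambda(\varphi)$ as a cocharacter. In the definition of $\cN$ we may take $P$ standard and $\varpi$ a fundamental coweight. Then $(\varpi,\cdot)$ is a dominant rational character of $P$, and its degree on a $P$-reduction of a semistable bundle has a fixed sign. Since $T_{V_\nu}$ shifts $\kappa$ by $-\nu$, there is a universal sign $\epsilon$ with the following property: for fixed finite $B$,
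\begin{equation}\label{eq:unstable}
j^*\Eis_P(V_\nu*B)=0\quad\text{for all $V$ and all $\nu$ with $\epsilon(\varpi,\nu)$ large enough.}
\end{equation}

Consider the roots together with the linear forms $(w\varpi,\cdot)$, for $w$ in the Weyl group. These are finitely many rational forms. So there is a $\Gamma$-invariant $\eta$ in the coroot lattice on which each of them has the same sign (possibly zero) as on $\lambda$. Let $V_n\in\Rep(\LG)$ extend the irreducible representation of $\hG$ with extreme weight $\epsilon n\eta$. Since $\eta$ and $\lambda$ are orthogonal to the same roots, $\epsilon n\eta$ is the only weight of $V_n$ maximizing $\epsilon(\cdot,\lambda)$. It gives a simple eigenvalue $\beta_n$ of a fixed Frobenius element on $V_n\circ\varphi$, and no other eigenvalue has the same absolute value.

After completing $\cO^{\hG}$ at $\m$, this eigenvalue splits off a line bundle from $V_n\otimes\cO$. Let $L_n$ be the action of this line bundle. For finite $Y$, the object $L_nY$ is the generalized $\beta_n$-eigenspace of Frobenius on $T_{V_n}Y$.

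Let $Y=\Eis_P(B)_\varphi\in\cN$ and write $\lambda(\varphi_M)=w\lambda$. Then $(\varpi,w\lambda)>0$, and hence $(\varpi,w\eta)>0$. By Cayley--Hamilton, the eigenvalues of Frobenius on $T_{(V_n)_\nu}B$ are among those on $(V_n)_\nu\circ\varphi_M$. So in Proposition \ref{pro:filt} only the piece containing the weight $\epsilon nw\eta$ contributes to $L_nY$. For this piece $\epsilon(\varpi,\nu)=n(\varpi,w\eta)$ tends to infinity, and \eqref{eq:unstable} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Once the action of $\Lambda$ is fixed, there are no higher extensions between discrete series \cite{Mey}. So Lemma \ref{lem:ff} embeds $\cT$ fully faithfully in the category of direct sums of shifts of discrete series. As $\cT$ is closed under summands, it remains to show that each $\pi$ occurs in some $j^*A$.

Suppose not. Then $i_{b!}\pi$ is left orthogonal to $\cT$, so it lies in the localizing subcategory generated by $\cN$. Being compact, it lies in the thick subcategory generated by finitely many objects of $\cN$ \cite{Nee}. Hence $Y=L_ni_{b!}\pi$ satisfies $j^*Y=0$ for large $n$, and Lemma \ref{lem:euler} gives $\chi(Y,Y)=0$. But $L_n$ is an equivalence, so $\chi(Y,Y)=\chi(\pi,\pi)=1$.
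\end{proof}

\subsection{Comparison with shtuka cohomology}

\begin{pro}\label{pro:compare}
Let $b,b'$ be basic, let $\rho$ be a discrete series of $G_b(F)$ with isolated parameter, and let $V=r_\mu$. Then
\[
[i_{b'}^*T_Vi_{b*}\rho]-[i_{b'}^*T_V\cF_\rho]\in\Groth(G_{b'}(F)\times W_E)
\]
is non-elliptic.
\end{pro}

\begin{proof}
Fix $w\in W_E$ and a finite length representation $\sigma$ of $G_{b'}(F)$. For every $A$ we have $\Hom^*(\sigma,i_{b'}^*T_VA)=\Hom^*(Y,A)$, where $Y=V^\vee*i_{b'!}\sigma$ is finite. The element $w$ acts through an automorphism of $Y$; let $Y=\bigoplus Y_\beta$ be the decomposition into generalized eigenspaces. By Lemma \ref{lem:euler},
\[
\chi(Y_\beta,i_{b*}\rho)=\chi(j_!j^*Y_\beta,\cF_\rho)=\chi(Y_\beta,\cF_\rho).
\]
Multiply by $\beta$ and sum. We find that the trace of $w$ on our difference, an element of $\Groth(G_{b'}(F))\otimes k$, has Euler--Poincar\'e pairing zero with every $\sigma$. This pairing is the inner product of characters on the elliptic set \cite[\S III.4]{SS}. So the trace is non-elliptic, and we conclude by linear independence of characters of $W_E$.
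\end{proof}

\section{A commutation relation on the local Hecke stack}\label{sec:comm}

\subsection{The main result}

The sheaf $X$ is proper and cohomologically smooth, and the cohomology of a local system on $X$ is that of the corresponding representation of $W$. Let $k(-1)$ be the local system given by $\rH^2_c$ of the affine line over the untilt. On $X^2$, with coordinates $(x,y)$, Tate twists are pulled back from the first factor.

The diagonal $\Delta$ is the zero locus of the canonical section of the line bundle $\cO(y)|_x$. Pro-\'etale locally this section is the evaluation map $\mathcal{BC}(\cO(1))\to\mathbf A^1$ at $x$, which is pro-\'etale \cite[\S II.2]{FS}. So the Chern class with supports gives an isomorphism $k\cong\Delta^!k(1)[2]$. In particular $k(1)[2]$ is the dualizing complex of $X$, and $k(1)$ is the cyclotomic character.

For sheaves $S,S'$ on a stack over $X^2$ and a map $f\colon\Delta^*S\to\Delta^*S'$, define
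\[
\gys(f)\colon\ S\to S\otimes\Delta_*k\xrightarrow{f}S'\otimes\Delta_*k\to S'(1)[2].
\]
The class $[\Delta]=\gys(1)=c_1(\cO(y)|_x)$ has integral $1$ over $x$, so it is nonzero.

Let $\Hk^1\to X$ and $\Hk^2\to X^2$ be the local Hecke stacks. A sheaf at $x$ and a sheaf at $y$ can be convolved in either order. Away from $\Delta$ both results are the external product, functorially in both sheaves. For Satake sheaves this identification extends to the fusion isomorphism
\[
\cS_U*\cS_V\cong\cS_V*\cS_U=\cS_{U\boxtimes V}
\]
\cite[\S VI.9]{FS}. So a morphism $\xi\colon\cS_U\to\cS_{U'}(1)[2]$ at $x$ has a commutator with $\cS_V$ at $y$:
\[
[\xi,V]=1*\xi-\xi*1\colon\ \cS_{U\boxtimes V}\to\cS_{U'\boxtimes V}(1)[2].
\]
It vanishes away from $\Delta$.

\begin{thm}\label{thm:comm}
There is a morphism $\xi\colon\cS_\g\to\cS_1(1)[2]$ such that $[\xi,V]=\gys(\mathrm{act}_V)$ for all $V\in\Rep(\LG)$, where $\mathrm{act}_V\colon\g\otimes V\to V$ is the action.
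\end{thm}

\begin{proof}
\emph{Step 1: the shape of a commutator.} Let $U\in\Rep(\LG)$ satisfy $U^{\hG}=0$, and let $\xi\colon\cS_U\to\cS_1(1)[2]$ be any morphism. Put $S=\cS_{U\boxtimes V}$ and $S'=\cS_{1\boxtimes V}$. As $S'$ is ULA over $X^2$, we have $\Delta^!S'(1)[2]=\Delta^*S'$. This gives an exact sequence
\[
\Ext^1_{X^2\smallsetminus\Delta}(S,S'(1))\to\Hom_{\LG}(U\otimes V,V)\xrightarrow{\gys}\Ext^2(S,S'(1))\to\Ext^2_{X^2\smallsetminus\Delta}(S,S'(1)).
\]
On geometric fibres away from $\Delta$, the sheaves $S$ and $S'$ lie in a semisimple category of perverse sheaves and have no common constituent. So $\Ext^{\le1}$ vanishes on these fibres, and the first term is zero. Thus $[\xi,V]=\gys(f_V)$ for a unique $f_V\colon U\otimes V\to V$. The same uniqueness holds \'etale locally on $X^2$.

Commutators are natural in $V$ and satisfy $[\xi,V\otimes V']=[\xi,V]*1+1*[\xi,V']$. By uniqueness $f_V$ is natural, and $f_{V\otimes V'}=f_V\otimes1+1\otimes f_{V'}$. By the Tannakian formalism, $f_V=\mathrm{act}_V\circ(\theta\otimes1)$ for an equivariant map $\theta\colon U\to\operatorname{Lie}\hG$. Its image lies in $\g$ because $U^{\hG}=0$. It suffices to find $(U,\xi)$ for which $\theta$ is onto $\g$, since we can then restrict $\xi$ along an equivariant section.

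\emph{Step 2: a cohomology class.} Let $a$ be the highest root of a simple factor of $G_{\overline F}$. The Schubert variety $\Gr_{\le a^\vee}$ is the union of the base point and the cell $\Gr_{a^\vee}$. This cell is an affine line bundle over a flag variety, and $T$ acts by $\pm a$ on the fibre through the point $a^\vee$ \cite[Proposition VI.2.4]{FS}. So the compactly supported cohomology of the cell begins with $\rH^2_c=k(-1)$. Being in the lowest degree, its generator lifts canonically to an $L^+G_{\mathrm{ad}}$-equivariant class. Its restriction to the point $a^\vee$ is the $L^+T$-equivariant Euler class of the fibre.

The sum of these classes over the simple factors descends to a class $t\in\rH^2(-,k(1))$ on a closed substack of $\Hk^1$. Put $V_0=\bigoplus_aV_{a^\vee}$. Cup product with $t$ is a map $\cS_{V_0}\to\cS_{V_0}(1)[2]$, or by duality a map $\cS_{V_0^\vee\otimes V_0}\to\cS_1(1)[2]$. Let $\xi$ be its restriction to the complement $U$ of the $\hG$-invariants. On the invariants the map is given by degree two classes on $X/L^+G_{\mathrm{ad}}$. These come from $X$, since $G_{\mathrm{ad}}$ is semisimple, and so their commutators vanish.

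\emph{Step 3: surjectivity.} By \'etale local uniqueness we may enlarge $F$ and assume $G$ is split. If $\theta$ is not onto, it has zero component in some simple ideal $V\subset\g$. Then $[t,V]=0$.

Let $a$ be the highest root of the corresponding factor of $G$, and let $\gamma\in X_*(T)$ be the highest weight of $V$, so that $\langle a,\gamma\rangle>0$. Modifying the trivial $T$-bundle by $a^\vee$ at $x$ and by $\gamma$ at $y$ defines a section $X^2\to\Hk^2$. Along it $\cS_{V_{a^\vee}\boxtimes V}$ is invertible, and both convolution maps are isomorphisms. So the two terms of $[t,V]$ become the pullbacks of $t$ along two maps $X^2\to X/L^+T\to\Hk^1$. One classifies the modification by $a^\vee$ at $x$ of the trivial $T$-bundle, and the other that of the $T$-bundle $\gamma(\cO(\pm y))$. By Step 2 their difference is
\[
\pm\langle a,\gamma\rangle\,c_1(\cO(y)|_x)=\pm\langle a,\gamma\rangle[\Delta]\ne0,
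\]
a contradiction.
\end{proof}

Applying Hecke functors, we obtain a natural transformation $\xi_A\colon T_\g A\to A(1)[2]$ such that
\begin{equation}\label{eq:comm}
T_V(\xi_A)-\xi_{T_VA}=\gys(\mathrm{act}_V)\qquad\text{on }\Bun_G\times X^2 .
\end{equation}
On the diagonal the right side is a multiple of a class in $\rH^2(W,k(1))$, which dies when the Weil group action is forgotten. So the underlying transformation $\g*A\to A[2]$ commutes with all the functors $V*-$.

\subsection{Consequences for eigensheaves}

Let $\psi\colon W\to\LG(k)$ be a continuous parameter, not necessarily semisimple. Let $\cA\ne0$ be a Hecke eigensheaf with eigenvalue $\psi$. Thus there are isomorphisms $T_V\cA\cong\cA\boxtimes(V\circ\psi)$ for all $V\in\Rep((\LG)^I)$, natural in $V$ and compatible with composition and fusion.

Write $\sE=\Hom^*(\cA,\cA)$ and $\rH^i(V)=\rH^i(W,V\circ\psi)$. By the K\"unneth formula, $T_V$ induces a homomorphism of graded algebras
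\[
T_V\colon\sE\to\sE\otimes\rH^*(\End V).
\]
Call $r\in\sE$ \emph{linear} if the $\rH^0$-component of $T_V(r)$ is $r\otimes1$ for all $V$. Let $\sE^{\mathrm{lin}}$ be the subalgebra of linear elements. Put
\[
\Xi=\rH^0(\g^*(1))=\rH^2(\g)^*,\qquad k[\Xi]=\Sym\rH^2(\g).
\]
A point $\zeta\in\Xi$ defines a bilinear form $q_\zeta(c,c')=\langle\zeta,[c,c']\rangle$ on $\rH^1(\g)$.

By Poincar\'e duality on $X$, the morphism $\xi_\cA$ amounts to linear maps $\rH^i(\g)\to\sE^i$, which we denote $c\mapsto a_c$.

\begin{pro}\label{pro:eigen}
\begin{enumerate}
\item The $a_c$ with $c\in\rH^2(\g)$ define an injective homomorphism from $k[\Xi]$ to the centre of $\sE^{\mathrm{lin}}$.
\item Suppose $\sE^{\mathrm{lin}}$ has no nonzero supercentral element of odd degree. Then $q_\zeta$ is nondegenerate for $\zeta$ in a dense open subset of $\Xi$.
\end{enumerate}
\end{pro}

\begin{proof}
All signs below depend only on degrees. Under $T_V\cA=\cA\boxtimes V$ we have $\xi_{T_V\cA}=\xi_\cA\boxtimes1$. Take the cup product of \eqref{eq:comm} with $c\in\rH^i(\g)$ in the variable $x$, and integrate over $x$. This gives
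\begin{equation}\label{eq:ac}
T_V(a_c)=a_c\otimes1\pm1\otimes c_V,
\end{equation}
where $c_V$ is the image of $c$ in $\rH^i(\End V)$. So $a_c$ is linear for $i>0$. Note that $c\mapsto c_\g$ is injective, because $\ad\g$ is a direct summand of the $\LG$-module $\End\g$.

Let $r$ be linear and homogeneous, and let $r_1(V)$ be the $\rH^1$-component of $T_V(r)$. Compute $T_{V\boxtimes V'}(r)$ in both orders. Its components of bidegree $(1,0)$ and $(0,1)$ are $r_1(V)\otimes1$ and $1\otimes r_1(V')$. Restricting to the diagonal gives
\[
r_1(V\otimes V')=r_1(V)\otimes1+1\otimes r_1(V').
\]
By naturality with respect to the Lie bracket, $r_1(\g)$ is killed by the map $\End\g\to\Hom(\g\otimes\g,\g)$ whose kernel is $\operatorname{Der}\g=\ad\g$. Since $\LG$-modules are semisimple, it follows that $r_1(\g)=\sum_m r^{(m)}\otimes(d_m)_\g$ for some $r^{(m)}\in\sE$ and $d_m\in\rH^1(\g)$.

Naturality of $\xi$ says that $r\circ\xi_\cA=\xi_\cA\circ T_\g(r)$. Evaluating on $c$ gives the supercommutators
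\begin{equation}\label{eq:bracket}
[r,a_c]=0\quad(c\in\rH^2(\g)),\qquad [r,a_c]=\pm\sum_m a_{[d_m,c]}\,r^{(m)}\quad(c\in\rH^1(\g)).
\end{equation}

(1) Centrality is the first formula of \eqref{eq:bracket}. Let $(e_i)$ be a basis of $\rH^2(\g)$. For $f\in k[\Xi]$, equation \eqref{eq:ac} gives
\[
T_\g(f)=f\otimes1\pm\sum_i\frac{\partial f}{\partial e_i}\otimes(e_i)_\g .
\]
So the kernel of $k[\Xi]\to\sE$ is a proper ideal stable under differentiation. It is therefore zero.

(2) Suppose $q_\zeta$ is degenerate at the generic point, and let $(c_i)$ be a basis of $\rH^1(\g)$. There are $z_i\in k[\Xi]$, homogeneous of one degree and not all zero, such that $\sum_iz_i\cdot[d,c_i]=0$ in $k[\Xi]$ for all $d\in\rH^1(\g)$. By \eqref{eq:bracket} the odd element $a=\sum_iz_ia_{c_i}$ is supercentral in $\sE^{\mathrm{lin}}$, so $a=0$. But the $\rH^1$-component of $T_\g(a)$ is $\pm\sum_iz_i\otimes(c_i)_\g$, which is nonzero by (1).
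\end{proof}

\section{The group attached to a discrete series}\label{sec:group}

In this section $\rho$ is a discrete series of $G_b(F)$, with $b$ basic, whose parameter $\varphi$ is isolated. Let $\Pi$ be the set of discrete series $\pi$, on all basic strata, such that a shift of $\cF_\pi$ is a summand of some $V*\cF_\rho$.

\subsection{An equivariant algebra}

Define a graded $\hG$-algebra
\[
R=\Hom^*(\cF_\rho,k[\hG]*\cF_\rho),\qquad\text{so that}\qquad(V\otimes R)^{\hG}=\Hom^*(\cF_\rho,V*\cF_\rho).
\]
Consider the homotopy category of sums of shifts of the $\cF_\pi$, $\pi\in\Pi$. It is semisimple. The functor $\Phi(A)=\Hom^*(\cF_\rho,k[\hG]*A)$ identifies it with the category of graded equivariant right $R$-modules, because it matches the compact projective generators $V*\cF_\rho$ with the modules $V\otimes R$. It takes $V*-$ to $V\otimes-$.

The endomorphism algebras of the $V\otimes R$ are finite products of matrix algebras. So the category of \emph{ungraded} equivariant $R$-modules is also semisimple, with simple objects $\Phi(\cF_\pi)$, $\pi\in\Pi$. In particular $R^{\hG}=k$, and $R$ has no $\hG$-stable right ideals other than $0$ and $R$.

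A natural transformation $U*A\to A[2n]$ which commutes with all $V*-$ gives a map from $U$ to the centre of $R$, and it acts on each $\Phi(A)$ through this map. In this way the spectral action gives a central equivariant homomorphism $\cO\to R$, and $\xi$ gives one $\Sym\g\to R$.

\begin{lem}\label{lem:orbit}
Let $K$ be a linear algebraic group. Let $R$ be a $K$-algebra with $R^K=k$ and with no stable right ideals other than $0$ and $R$. Let $B\subset R$ be a finitely generated, stable, central subalgebra. Then $B$ is reduced and $\Spec B$ has a dense open orbit $K\cdot s$. Taking the fibre at $s$ is an equivalence from $K$-equivariant $R$-modules to $K_s$-equivariant $R/\m_sR$-modules.
\end{lem}

\begin{proof}
Every nonzero stable ideal $J\subset B$ satisfies $JR=R$. So $B$ is reduced. By Rosenlicht's theorem there is a stable dense open $O\subset\Spec B$ with an affine geometric quotient. Let $J=(f_1,\dots,f_n)$ be the ideal of its complement.

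For each $m$ we can write $1=\sum f_i^mr_i$ with $r_i\in R$. Multiplication by the $r_i$ contracts the Koszul complex of $(f_i^m)$ on any $R$-module. So $R$-modules have no local cohomology along $J$, and restriction to $O$ is an equivalence onto quasi-coherent $R|_O$-modules. In particular $k[O]\subset R$, whence $k[O]^K=k$ and $O$ is a single orbit. The last assertion follows by equivariant descent.
\end{proof}

The pair $(K_s,R/\m_sR)$ again satisfies the hypotheses of the lemma. So we may apply the lemma twice.

First take for $B$ the image of $\cO$. We obtain a parameter $\psi$ with semisimplification $\varphi$, its centralizer $S_\psi$, and a graded $S_\psi$-algebra $R'$. Then take for $B$ the image of $\Sym\g$ in $R'$. We obtain a point $\zeta\in\g^*$, its stabilizer $K\subset S_\psi$, and an ungraded $K$-algebra $R''$.

Let $M_\pi$ be the simple $K$-equivariant $R''$-module corresponding to $\pi\in\Pi$. The Weil group acts on $V\otimes\Phi(A)$ by the tautological matrices in $\End V\otimes\cO$. Hence, with the grading forgotten,
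\begin{equation}\label{eq:mult}
\Hom^*(\cF_\pi,T_{r_\mu}\cF_{\pi'})\cong\Hom_{K,R''}\bigl(M_\pi,(r_\mu\circ\psi)\otimes M_{\pi'}\bigr)
\end{equation}
as representations of $W_E$.

\subsection{Finiteness of the stabilizer}

\begin{thm}\label{thm:finite}
The point $\zeta$ lies in $\Xi=\rH^0(\g^*(1))$, and $K/Z$ is finite.
\end{thm}

\begin{proof}
Let $x\colon\Spec k\to\Spec\cO/\hG$ be the point $\psi$, and put $\cA=(x_*k)*\cF_\rho$. By the projection formula this is a Hecke eigensheaf with eigenvalue $\psi$ \cite[\S X.1]{FS}. It is a sum of shifts of the $\cF_\pi$, $\pi\in\Pi$.

\emph{Step 1: $\cA\ne0$.} The algebra $R$ is the cohomology of an equivariant complex $\mathbf R$ of $\cO$-modules, and $R\Hom(\cF_\rho,\cA)$ is the derived fibre of $\mathbf R$ at $\psi$. The localization of $\mathbf R$ at the generic point of the orbit of $\psi$ is nonzero, and its cohomology is killed by the maximal ideal. So its derived fibre at that point is nonzero. By equivariance the same is true at $\psi$.

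\emph{Step 2: $\sE^{\mathrm{lin}}$ has no nonzero odd supercentral element.} The isomorphisms $V*\cA\cong\cA\otimes V$ make $\Phi(\cA)$ an equivariant $k[\hG]\otimes R$-module. Thus $\Phi(\cA)=k[\hG]\otimes M$ for a graded $R$-module $M$. An endomorphism of $\cA$ is linear exactly when it commutes with $k[\hG]$, so $\sE^{\mathrm{lin}}$ is the graded endomorphism algebra of $M$.

The ring $\cO$ acts on $M$ through $\psi$, and $S_\psi=\operatorname{Aut}(x)$ acts compatibly. So $M$ is a nonzero $S_\psi$-equivariant $R'$-module. By semisimplicity it is a direct sum of summands of modules $V\otimes R'$, hence projective. Its trace ideal is nonzero and stable, hence equal to $R'$. So $M$ is a generator, and $\sE^{\mathrm{lin}}$ has the same supercentre as $R'$. The odd supercentral elements of $R'$ anticommute, so they generate a stable nil ideal. This ideal must be zero.

\emph{Step 3: genericity of $\zeta$.} The map $\g\to R'$ acts on $M$ by the composite $\g\to\Xi^*=\rH^2(\g)\to\sE^2$. Since $M$ is faithful, Proposition \ref{pro:eigen}(1) shows that the image of $\Sym\g$ in $R'$ is exactly $k[\Xi]$. So $S_\psi\cdot\zeta$ is open and dense in $\Xi$. By Step 2 and Proposition \ref{pro:eigen}(2), the form $q_\zeta$ is nondegenerate.

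\emph{Step 4: conclusion.} Let $\mathfrak c$ and $\mathfrak i$ be the kernel and image of the $W$-equivariant map $\g\to\g^*(1)$, $u\mapsto u\cdot\zeta$. As the orbit of $\zeta$ is open, this map is surjective on $\rH^0$. As $q_\zeta$ is nondegenerate, it is injective on $\rH^1$. So $\rH^0(\g)\to\rH^0(\mathfrak i)$ is surjective and $\rH^1(\g)\to\rH^1(\mathfrak i)$ is injective. Therefore $\rH^1(\mathfrak c)=0$.

Since $\ell\ne p$, the Euler characteristic of $\mathfrak c$ is zero. Hence $\rH^0(\mathfrak c)=0$, and $\rH^0(\mathfrak c)$ is the Lie algebra of $K/Z$.
\end{proof}

\subsection{The discrete parameter}

\begin{pro}\label{pro:sl2}
There is a discrete parameter $\phi$ with $\phi^\ssi=\varphi$ and $K\subset S_\phi$. After conjugation, the Weil--Deligne form of $\psi$ is $(\phi^\ssi,N)$ for some $N$ fixed by $K$.
\end{pro}

\begin{proof}
Let $(r,N)$ be the Weil--Deligne form of $\psi$. The unipotent part of $r(\mathrm{Frob})$ fixes $r$, $N$ and $\zeta$. So it lies in $K$, and is trivial by Theorem \ref{thm:finite}. Thus we may take $r=\varphi$.

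Identify $\g^*$ with $\g$ by the Killing form. Then $N\in\g_1$, $\zeta\in\g_{-1}$ and $[N,\zeta]=0$. Consider the bracket
\[
\beta\colon\g_1\times\g_{-1}\to\g_0 .
\]
The image of its differential at a pair is the orthogonal complement of the centralizer of that pair in $\g_0$. Let $O\subset\g_1^K\times\g_{-1}^K$ be the open cone of pairs whose centralizer in $\g_0$ is zero. It contains $(N,\zeta)$ by Theorem \ref{thm:finite}. As $K$ acts through a finite group, the map $\beta\colon O\to\g_0^K$ is smooth. Its image is an open cone containing $\beta(N,\zeta)=0$, so it is all of $\g_0^K$.

Choose $(N',\zeta')\in O$ with $[N',\zeta']=h$. Then $(N',h,\zeta')$ is a $K$-fixed $\mathfrak{sl}_2$-triple, giving $\vartheta\colon\SL_2\to\hG$. Put
\[
\phi(w,g)=\varphi(w)\,\vartheta\bigl(\mathrm{diag}(|w|^{-1/2},|w|^{1/2})\,g\bigr).
\]
This is a parameter with semisimplification $\varphi$. Its centralizer is that of $(\varphi,N',\zeta')$, which contains $K$ and is finite modulo $Z$.
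\end{proof}

\begin{cor}\label{cor:iso}
If $\phi$ is a discrete parameter, then $\phi^\ssi$ is isolated.
\end{cor}

\begin{proof}
We show by induction on the semisimple rank of $G$ that:
\begin{enumerate}
\item[(a)] a non-isolated $\varphi$ is the semisimplification of an essentially tempered parameter which is not discrete;
\item[(b)] the parameter of a discrete series is the semisimplification of an essentially tempered parameter.
\end{enumerate}
For (a), let $\varphi$ come from a discrete series $\sigma$ of $M_c(F)$ as in the definition. By (b) for $M$ we have $\varphi_\sigma=\phi_M^\ssi$, with $\phi_M(W)$ bounded modulo $Z(\hat M)$. The condition on $e(\sigma)$ makes it bounded modulo $Z(\hG)$. As a parameter of $G$ it is not discrete, being centralized by $Z(\hat M)^\Gamma$.

Statement (b) follows from (a) and Proposition \ref{pro:sl2}. The corollary follows from (a) and Lemma \ref{lem:unique}.
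\end{proof}

\section{Application to local shtuka spaces}\label{sec:app}

\subsection{Multiplicities and signs}

Let $\rho$ be a discrete series with $\varphi_\rho=\phi^\ssi$ and $\phi$ discrete, and let $\omega$ be its central character on $\Lambda$. By Corollary \ref{cor:iso}, all of \S\ref{sec:group} applies. By Proposition \ref{pro:sl2} and Lemma \ref{lem:unique} we may assume $K\subset S_\phi$.

\begin{pro}\label{pro:H}
There are a subgroup $Z\subset H\subset K$, a cocycle $\alpha$ of $H/Z$, and a bijection $\pi\mapsto\tau_\pi$ from $\Pi$ to the set of irreducible $\alpha$-projective representations of $H$, such that
\[
\Hom^*(\cF_\pi,T_{r_\mu}\cF_{\pi'})\cong\Hom_H(\tau_\pi^\vee\otimes\tau_{\pi'},\ r_\mu\circ\psi|_{W_E})
\]
as ungraded representations of $W_E$. If $\pi$ is a representation of $G_{b'}(F)$, then $Z$ acts on $\tau_\pi$ by $\kappa(b')$.
\end{pro}

\begin{proof}
The group $Z$ acts trivially on $R$, because a Hecke operator with nontrivial central character changes the connected component of $\Bun_G$. Every irreducible representation of the finite group $K/Z$ occurs in some $V\in\Rep(\hG/Z)$, and $(V\otimes R'')^K$ is finite-dimensional. So $R''$ is finite-dimensional.

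Since $R''$ has no nontrivial stable ideals, it is semisimple and $K$ permutes its simple factors transitively. Let $H$ be the stabilizer of one factor $\End(U)$. Then $U$ is a projective representation of $H/Z$. The $K$-equivariant right $R''$-modules correspond to the $H$-equivariant right $\End(U)$-modules. These are the modules $U'\otimes U^\vee$, where $U'$ is a projective representation of $H$ with the same cocycle as $U$. Define $\tau_\pi$ to be the dual of the $U'$ attached to $M_\pi$. The formula is now \eqref{eq:mult}.

By our indexing of Hecke operators, $Z$ acts on $\tau_\pi$ by $\kappa(b')-\kappa(b)$. Finally we tensor all the $\tau_\pi$ with a one-dimensional projective representation of $H$ extending $\kappa(b)$.
\end{proof}

\begin{pro}\label{pro:even}
The spaces $\Hom^*(\cF_\pi,V*\cF_{\pi'})$ are concentrated in even degrees, and $\deg(\pi)/\dim\tau_\pi$ is constant on $\Pi$.
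\end{pro}

\begin{proof}
Let $n_V(\pi,\pi')$ be the dimension of this space and $m_V(\pi,\pi')$ its Euler characteristic. By Proposition \ref{pro:H},
\begin{equation}\label{eq:n}
\sum_\pi n_V(\pi,\pi')\dim\tau_\pi=\dim V\cdot\dim\tau_{\pi'} .
\end{equation}

Let $V=r_\mu$, let $\pi'$ be a representation of $G_{b_1}(F)$, and let $b_2$ be the basic class with $\kappa(b_2)=\kappa(b_1)-\mu$. Let $\Theta$ be the character of $i_{b_2}^*(V*i_{b_1*}\pi')$. By \cite[Theorem 6.5.2 and \S3.3]{HKW}, applied to $G_{b_2}$, we have for strongly regular $g$ in an elliptic maximal torus $S\subset G_{b_2}$
\[
\Theta(g)=(-1)^{\operatorname{rk}G_{b_1}-\operatorname{rk}G_{b_2}}\sum_{\nu\in X_*(S)}\dim V[\nu]\cdot\Theta_{\pi'}(\iota_\nu g).
\]
Here the $\iota_\nu$ are admissible embeddings of $S$ into $G_{b_1}$, and $\operatorname{rk}$ is the semisimple $F$-rank. By Proposition \ref{pro:compare}, the left side equals $\sum_\pi m_V(\pi,\pi')\Theta_\pi(g)$.

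The constant term in the local character expansion of a discrete series $\pi$ is $(-1)^{\operatorname{rk}}\deg(\pi)$, and the other terms are homogeneous of negative degree \cite{HC,Rog}. Comparing constant terms near $g=1$ gives
\begin{equation}\label{eq:m}
\sum_\pi m_V(\pi,\pi')\deg(\pi)=\dim V\cdot\deg(\pi').
\end{equation}

Put $u(\pi)=\deg(\pi)/\dim\tau_\pi>0$. Since $m_V\le n_V$, equations \eqref{eq:n} and \eqref{eq:m} show that $u(\pi')$ is at most the average of the $u(\pi)$ with weights $n_V(\pi,\pi')\dim\tau_\pi$. Equality holds only if $m_V(\pi,\pi')=n_V(\pi,\pi')$ for all $\pi$.

Each stratum contains finitely many members of $\Pi$, and any two members of $\Pi$ satisfy $n_V(\pi,\pi')>0$ for some irreducible $V$. Taking $\pi'$ to maximize $u$ on its stratum shows that $u$ is constant on each stratum. Applying the inequality in both directions between two strata shows that $u$ is constant. So equality always holds, and $m_V=n_V$.
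\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sub:proof}

Suppose first that $G$ is a $B$-inner form of a quasi-split group $G^*$. Then $\Bun_G\cong\Bun_{G^*}$, compatibly with Hecke operators, so the preceding results apply. We twist the $\tau_\pi$ by a projective character to account for the shift in $\kappa$. By Theorem \ref{thm:disc},
\[
i_1^*T_{r_\mu}\cF_{\rho'}=\bigoplus_{\pi\in\Pi(G)}\pi\otimes\Hom^*(\cF_\pi,T_{r_\mu}\cF_{\rho'})
\]
for every $\rho'\in\Pi$. Propositions \ref{pro:H} and \ref{pro:even} compute the class of this complex, and by Proposition \ref{pro:sl2} we may replace $\psi$ by $\phi^\ssi$ in the Grothendieck group. Now (1) follows from \eqref{eq:sht} and Proposition \ref{pro:compare}. Statement (2) is part of Proposition \ref{pro:even}.

For general $G$, choose a $z$-embedding $G\to G'$ \cite[\S5.1]{Kal2}. The centre of $G'$ is connected, so $G'$ is a $B$-inner form of a quasi-split group. For every basic $b'\in B(G)$ we have $G'_{b'}(F)=Z(G')(F)\,G_{b'}(F)$, and this group surjects onto $(G'/G)(F)$. Extend $\rho$ to a discrete series $\tilde\rho$ of $G'_b(F)$. Its parameter lifts $\phi^\ssi$, so it equals $\phi'^{\,\ssi}$ for a discrete lift $\phi'$ of $\phi$.

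Apply the theorem to $\tilde\rho$, and let $H$ be the image in $S_\phi$ of the resulting group $H'$. Put $Z'=Z(\hG')^\Gamma$. By \emph{loc.\ cit.}, $Z'\to Z$ is surjective and $S_{\phi'}/Z'=S_\phi/Z$. So $\Irr_\alpha(H,\kappa(b'))=\Irr_\alpha(H',\kappa(b'))$ for basic $b'\in B(G)$. The members of $\Pi(G'_{b'})$ have the same parameter, hence the same central character. They therefore restrict to distinct discrete series of $G_{b'}(F)$, with the same normalized formal degrees. These restrictions form $\Pi(G_{b'})$.

At infinite level $\Sht_{G',b,\mu}=G'_b(F)\times^{G_b(F)}\Sht_{G,b,\mu}$. By Frobenius reciprocity, $\Mant_{b,\mu}$ commutes with restriction from $G'$ to $G$. This proves (1) and (2) in general.

If $\phi$ is trivial on $\SL_2$, then every representation with parameter $\phi$ is supercuspidal. All terms of $\mathrm{err}$ have this parameter. A non-elliptic virtual sum of supercuspidal representations is zero \cite[Theorem C.1.1]{HKW}, which proves (3). \qed

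\subsection{Proof of Theorem \ref{second}}

Fix a Whittaker datum for the quasi-split form $G^*$. Conjecture G labels the members of all the packets $\Pi_\phi(G_{b'})$ by the irreducible representations $\tau^{\mathrm{en}}_\pi$ of $S_\phi$, and $\delta_{\pi,\pi'}=(\tau_\pi^{\mathrm{en}})^\vee\otimes\tau_{\pi'}^{\mathrm{en}}$ \cite[\S2.2]{HKW}.

Compare \eqref{eq:main} with \cite[Theorem 1.0.2]{HKW}, for all the groups $G_{b'}$. Characters of discrete series are linearly independent on the elliptic set. Also, every irreducible representation of $H$ or of $S_\phi$ occurs in a representation of $\hG$. It follows that $\Pi(G_{b'})=\Pi_\phi(G_{b'})$, and that
\begin{equation}\label{eq:dims}
\dim\Hom_H(\tau_\pi^\vee\otimes\tau_{\pi'},V)=\dim\Hom_{S_\phi}(\delta_{\pi,\pi'},V)\qquad\text{for all }V\in\Rep(\hG).
\end{equation}

Take $\pi=\pi'=\pi_0$, the member with $\tau^{\mathrm{en}}_{\pi_0}=1$. Some linear combination of characters of $\hG/Z$ equals $1$ at the identity and vanishes at all other elements of the finite group $S_\phi/Z$. For this combination \eqref{eq:dims} reads
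\[
\frac{(\dim\tau_{\pi_0})^2}{|H/Z|}=\frac1{|S_\phi/Z|}.
\]
As $H\subset S_\phi$, this forces $H=S_\phi$ and $\dim\tau_{\pi_0}=1$. In particular $\alpha$ is a coboundary on $S_\phi$.

Finally, suppose that $\hG$-conjugate elements of $S_\phi$ are conjugate in $S_\phi$. Then restrictions of characters of $\hG$ span the class functions on $S_\phi$ with any given central character on $Z$. So \eqref{eq:dims} gives $\tau_\pi^\vee\otimes\tau_{\pi'}\cong\delta_{\pi,\pi'}$. \qed

\end{document}
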